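\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{titlesec}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection.}{3pt}{}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\eps}{\varepsilon}
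\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\tr}{\operatorname{tr}_2}

\title{On Galois realizations of groups of type $E_6$ and $F_4$\\ over non-prime fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify certain representations of the elliptic braid group of type $E_6$ and determine the Galois action on them. Torsion points on elliptic curves then yield regular realizations over $\QQ(t)$ of the groups $E_6(q)$, ${}^2E_6(q)$ and $F_4(q)$ for $q=p^2$ and $q=p^3$, where $p$ runs through explicit residue classes.
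\end{abstract}

\tableofcontents

\section*{Introduction}

Let $k$ be a number field. A finite group {\it occurs regularly over $k(t)$} if it is the Galois group of an extension of $k(t)$ in which $k$ is algebraically closed. By Hilbert's irreducibility theorem, it is then a Galois group over $k$ as well. We are concerned with the following case of the regular inverse Galois problem:

\medskip
\noindent{\it Which exceptional groups of Lie type over a finite field $\FF_q$ occur regularly over $\QQ(t)$, in particular when $q$ is not a prime?}
\medskip

\noindent Over prime fields the rigidity method has been very successful. Thompson and Feit--Fong realized $G_2(p)$ for $p\geq 5$, and Malle \cite{Malle} realized $F_4(p)$, $E_6(p)$ and $E_8(p)$ for primes in certain residue classes, see \cite{MM}, Chap.~II. After the work of Yun \cite{Yun}, the congruence conditions were removed for $E_8(p)$, $p\geq 7$, by Guralnick and Malle \cite{GM}, and for $F_4(p)$, $p\geq 5$, by Guralnick, L\"ubeck and Yu \cite{GLY}.

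Over non-prime fields the known results mainly concern classical groups, see for instance \cite{MM}, Chap.~III, and \cite{DR}, \cite{DW}, \cite{Nesterov}. Khare, Larsen and Savin \cite{KLS} obtain groups $G_2(p^d)$ with $d$ large as Galois groups over $\QQ$, but not regularly and without determining $d$. We know of no published realization over $\QQ$, regular or not, of any of the groups in the following result (cf.~Cor.~\ref{cor:main}):

\medskip
\noindent{\bf Theorem:} {\it Let $p$ be an odd prime. The following simple groups occur regularly over $\QQ(t)$:
\begin{enumerate}
\item $E_6(p^3)$ if $p\equiv 2,4 \pmod 7$ or $p\equiv 4,7\pmod 9$,
\item ${}^2E_6(p^3)$ if $p\equiv 3,5 \pmod 7$ or $p\equiv 2,5\pmod 9$,
\item $F_4(p^3)$ if $p\not\equiv \pm1,\pm 8\pmod{63}$,
\item $E_6(p^2)$ if $p\not\equiv\pm1\pmod{24}$,
\item ${}^2E_6(p^2)$ if $p\equiv\pm2\pmod 5$ and $p\neq 3$.
\end{enumerate}}

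\noindent These are special cases of Thm.~\ref{thm:main}, which turns a rational point of order $n\geq 3$ on an elliptic curve over a number field $k$ into regular realizations over $k(t)$ of groups of type $E_6$ and $F_4$ over $\FF_p(\zeta_n+\zeta_n^{-1})$.

The proof is a rigidity argument on the rational variety $(E\otimes Q)/W$, where $E$ is an elliptic curve and $Q$, $W$ are the root lattice and the Weyl group of type $E_6$. We consider $E_6$-local systems on the complement of the discriminant whose local monodromy is a root element. Apart from degenerate cases, they turn out to correspond to characters of $\pi_1(E)$ up to inversion, and this correspondence is Galois equivariant. The graph automorphism then forces the arithmetic monodromy group to coincide with the geometric one, after a quadratic twist of $E$. No computer calculations are used.

The idea of producing real cyclotomic coefficient fields from torsion on elliptic curves goes back, in rank two, to Mestre \cite{Mestre}. Lam and Litt \cite{LL} construct rank two local systems from torsion characters of an elliptic curve by middle convolution. For $E_6$, the closest earlier work is that of Kr\"amer, Litt and Maculan \cite{KLM}, who obtain complex $E_6$-local systems from torsion characters of large order on Fano surfaces; see also \cite{BCELMP} for compatible systems over CM fields. Generation of simple Lie algebras by root elements arranged along an affine Dynkin diagram was studied by Draisma and in~'t~panhuis \cite{DP}. Our proofs do not depend on these papers.

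\section{Notation and basic results}

Let $\Phi$ be a root system of type $E_6$, with $(\alpha,\alpha)=2$ for $\alpha\in\Phi$, with root lattice $Q$ and Weyl group $W$. The simple roots $\alpha_1,\dots,\alpha_6$ are numbered as in Bourbaki, and $\alpha_0=-\theta$, where
$$\theta=\alpha_1+2\alpha_2+2\alpha_3+3\alpha_4+2\alpha_5+\alpha_6 .$$
The extended Dynkin diagram is the tree on $I=\{0,\dots,6\}$ formed by the three paths $4-2-0$, $4-3-1$ and $4-5-6$. Its symmetry $\pi=(1\,6)(3\,5)$ acts on $Q$, and $-\pi\in W$. Throughout, $p$ is an odd prime and $K$ is an algebraically closed field of characteristic $p$.

\subsection{Root elements.} (\cite{Carter})
Let $G$ be the simply connected Chevalley group of type $E_6$ over $K$, with maximal torus $\TT$, Lie algebra $\mathfrak g$ and group of algebraic automorphisms $\Aut(G)$. We let $G$ and $\mathfrak g$ act on a faithful module of dimension $27$. For $\alpha\in\Phi$ we have the elements $e_\alpha$, $h_\alpha$ coming from a Chevalley basis, the coroot $\alpha^\vee:K^\times\to\TT$, and the subgroup $S_\alpha\simeq\SL_2(K)$. For $i\in I$ we abbreviate $e_i=e_{\alpha_i}$, $f_i=e_{-\alpha_i}$, $h_i=h_{\alpha_i}$ and $S_i=S_{\alpha_i}$. Let $\langle\ ,\ \rangle$ be the $\Aut(G)$-invariant symmetric form on $\mathfrak g$ with $\langle e_\alpha,e_{-\alpha}\rangle=1$ and $\langle h_\alpha,h_\beta\rangle=(\alpha,\beta)$.

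There are commuting involutions $\sigma,\pi\in\Aut(G)$, both outer and defined over $\FF_p$, with
$$\sigma(e_i)=f_i,\quad \sigma(f_i)=e_i,\qquad \pi(e_i)=e_{\pi(i)},\quad \pi(f_i)=f_{\pi(i)}\qquad(i\in I).$$
Here $\sigma$ is the Chevalley involution $e_\alpha\mapsto-e_{-\alpha}$ followed by $e_\alpha\mapsto(-1)^{\hgt\alpha}e_\alpha$ (note that $\hgt\alpha_0=-11$ is odd). It inverts $\TT$. The fixed group $G^\pi$ of the graph automorphism $\pi$ is simple of type $F_4$. Its long root subgroups are the root subgroups of $G$ belonging to the roots fixed by $\pi$.

A {\it root element} of $G$ is an element $1+x$ with $x$ conjugate to $e_\theta$. All nontrivial elements of the group $1+Kx$ are then root elements, and
\begin{equation}\label{eq:Ad}
\Ad(1+x)\,y=y+[x,y]-\langle x,y\rangle x\qquad(y\in\mathfrak g).
\end{equation}

\begin{lem}\label{lem:pairs}
Let $g=(1+x)(1+y)$ be a product of two root elements, and put $\tr(g)=2+\langle x,y\rangle$.
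\begin{enumerate}
\item The characteristic polynomial of $g$ on $K^{27}$ is $(\xi^2-\tr(g)\xi+1)^6(\xi-1)^{15}$. In particular, $\tr(g)$ depends only on $g$. It is invariant under $\Aut(G)$, and $g^2$ is unipotent if $\tr(g)=\pm2$.
\item If $\tr(g)\neq2$, then $1+Kx$ and $1+Ky$ generate a conjugate of $S_\theta\simeq\SL_2(K)$, in which $g$ has trace $\tr(g)$.
\item If $\langle x,y\rangle=-1$, then $(1+x)(1+y)(1+x)=(1+y)(1+x)(1+y)$.
\end{enumerate}
\end{lem}

\begin{proof}
The stabilizers of $Kx$ and $Ky$ are parabolic, so they contain a common maximal torus. Hence we may assume that $x=e_\alpha$ and $y\in Ke_\beta$. If $\beta\neq-\alpha$, then $\langle x,y\rangle=0$ and $g$ is unipotent. If $\beta=-\alpha$, all claims are computations in $S_\alpha$, which acts on $K^{27}$ as the sum of six natural and fifteen trivial modules.
\end{proof}

\subsection{The elliptic braid group.}\label{sec:braid} (\cite{vdL}, \cite{Ion})
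Let $E$ be an elliptic curve in characteristic zero. Each root $\alpha$ defines a homomorphism $E\otimes Q\to E$, $P\otimes\mu\mapsto(\alpha,\mu)P$, whose kernel is connected and is the fixed locus of the reflection in $\alpha$. Let $Y=Y_E$ be the complement of these kernels. Their image in $(E\otimes Q)/W$ is a geometrically irreducible divisor, the {\it discriminant}. For $E$ defined over $\CC$, the {\it elliptic braid group} $\Gamma$ is the fundamental group of the orbifold $[Y/W]$.

Put $\Lambda=H_1(E(\CC),\ZZ)=\ZZ a\oplus\ZZ b$, where $(b,a)$ is positively oriented, and put $V=Q\otimes\RR$. Writing $(x,y)$ for $a\otimes x+b\otimes y$, we have $E(\CC)\otimes Q=(V\times V)/(Q\times Q)$. The preimage of $Y$ is
$$\widetilde Y=\{(x,y)\in V\times V\mid \text{for no }\alpha\in\Phi\text{ are both }(\alpha,x)\text{ and }(\alpha,y)\text{ integers}\}.$$
Let $A\subset V$ be the open fundamental alcove and let $s_i$ $(i\in I)$ be the reflections in its walls. They act on $y$ through their linear parts $\bar s_i$. We fix $c\in A$ with $\pi c=c$ and use the base point $o=(c,0)$. An element of $\Gamma$ is a homotopy class of paths in $\widetilde Y$ from $o$ to a translate of $o$ under $(Q\times Q)\rtimes W$. Paths are composed from left to right.

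For $\mu\in Q$ let $X^\mu$ be the segment from $o$ to $(c,\mu)$, and put $X_i=X^{\alpha_i}$. Let $T_i$ be a path from $o$ to $(s_ic,0)$ whose first coordinate runs through a segment and which satisfies $0<(\alpha_i,y)<1$ when it crosses the wall. Using the interval $(-1,0)$ instead gives $T_i^{-1}$. Each $T_i$ is a small loop around the discriminant.

\begin{thm}[van der Lek]\label{thm:vdL}
The group $\Gamma$ has the presentation with generators $T_i$ $(i\in I)$ and $X^\mu$ $(\mu\in Q)$ and relations $X^\mu X^\nu=X^{\mu+\nu}$,
\begin{align}
T_iT_jT_i&=T_jT_iT_j\ \text{ if $i,j$ are adjacent}, & T_iT_j&=T_jT_i\ \text{ otherwise},\label{eq:braid}\\
T_iX^\mu T_i&=X^{\mu+\alpha_i}\ \text{ if }(\mu,\alpha_i)=-1, & T_iX^\mu&=X^\mu T_i\ \text{ if }(\mu,\alpha_i)=0.\label{eq:bern}
\end{align}
\end{thm}

See \cite{Ion}, Section~3.1. The result is stated there for a $\CC^\times$-bundle over $[Y/W]$, and one divides by the central element $X_\delta$ represented by the fibre. Note that \eqref{eq:bern} gives
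\begin{equation}\label{eq:Xi}
X_j^{-1}T_iX_j=X_iT_i^{-1}\qquad\text{for adjacent }i,j .
\end{equation}
So $X_i$ is a product of two conjugates of $T_i$.

Every $g\in\SL(\Lambda)\simeq\SL_2(\ZZ)$ acts on $[Y/W]$ by a homeomorphism. It therefore induces an outer automorphism $g_*$ of $\Gamma$, which maps loops around the discriminant to such loops. Define $U,J\in\SL(\Lambda)$ by
$$Ua=a+b,\quad Ub=b,\qquad Ja=-b,\quad Jb=a .$$
We also need the sequence
\begin{equation}\label{eq:chain}
(i_1,\dots,i_{10})=(2,4,3,5,1,6,4,3,5,4).
\end{equation}
For $0\leq l\leq10$ the vector $\theta_l=\theta-\alpha_{i_1}-\dots-\alpha_{i_l}$ is a root, so that $\theta_l=s_{i_l}\cdots s_{i_1}\theta$. One has $\theta_{10}=\alpha_2$.

\begin{lem}\label{lem:SL2}
\begin{enumerate}
\item $U_*$ is represented by the automorphism which fixes $T_1,\dots,T_6$ and all $X^\mu$ and maps $T_0$ to $X_2T_0X_2^{-1}$.
\item $(-1)_*$ is represented by the automorphism $\pi:T_i\mapsto T_{\pi(i)}$, $X^\mu\mapsto X^{\pi\mu}$.
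\item $J_*(X_2)$ is conjugate to $vT_0v^{-1}T_2$, where $v=T_{i_{10}}^{\pm1}\cdots T_{i_1}^{\pm1}$ with suitable signs.
\end{enumerate}
\end{lem}

\begin{proof}
Consider paths in $\widetilde Y$ whose first coordinate passes from $A$ to $s_iA$, crossing the common facet once and meeting no other wall. The homotopy class of such a path is determined by its end points and by the component of $\RR\setminus\ZZ$ which contains $(\alpha_i,y)$ at the crossing.

(i) We have $U(x,y)=(x,x+y)$, and we join $o$ to $Uo$ by a segment. Then the $X^\mu$ are fixed. So is $T_i$ for $i\geq 1$, because $(\alpha_i,x)=0$ on the $i$-th wall. On the wall with index $0$ we have $(\alpha_0,x)=-1$. Hence the image of $T_0$ crosses with $(\alpha_0,y)\in(-1,0)$, and it ends at $(s_0c,\theta)$. Since $(\alpha_0,\alpha_2)=-1$ and $\alpha_2-\bar s_0\alpha_2=\theta$, the same holds for $X_2T_0X_2^{-1}$.

(ii) This holds because $-\pi\in W$ and $\pi o=o$.

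(iii) We have $J(x,y)=(y,-x)$. So $J_*(X_2)$ is freely homotopic to any path from $(c,-c)$ to $(c+\alpha_2,-c)$ in the affine space $V\times\{-c\}\subset\widetilde Y$. Let $s_{j_1}\cdots s_{j_m}$ be a word for the translation by $\alpha_2$, and let the path follow the corresponding gallery. A root $\beta$ satisfies $(\beta,-c)\in(0,1)$ if it is negative, and $(\beta,-c)\in(-1,0)$ if it is positive. Therefore we obtain $T_{j_1}^{\pm1}\cdots T_{j_m}^{\pm1}$, where the $r$-th exponent is $+1$ exactly if the root $\bar s_{j_1}\cdots\bar s_{j_{r-1}}\alpha_{j_r}$ is negative.

Since $\theta_{10}=\alpha_2$, we may use the word $s_{i_{10}}\cdots s_{i_1}\,s_0\,s_{i_1}\cdots s_{i_{10}}\,s_2$. The roots attached to $s_0$ and to the last letter are both $-\alpha_2$. The roots attached to the two letters $s_{i_l}$ are $\beta_l=s_{i_{10}}\cdots s_{i_{l+1}}\alpha_{i_l}$ and $-s_2\beta_l$. Now $(\beta_l,\alpha_2)=(\alpha_{i_l},\theta_l)=-1$, so $\beta_l\neq\pm\alpha_2$. Hence $\beta_l$ and $-s_2\beta_l$ have opposite signs.
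\end{proof}

\subsection{Rationality of the quotient.} (\cite{Looijenga}, \cite{BS})
The fixed lattice $Q^\pi$ has the basis $\alpha_2$, $\alpha_4$, $\alpha_3+\alpha_5$, $\alpha_1+\alpha_6$. It is the coroot lattice of a root system of type $F_4$, whose Weyl group is the centralizer $W^\pi$ of $\pi$ in $W$.

\begin{lem}\label{lem:rational}
Let $E$ be an elliptic curve over a number field $k$. Then $(E\otimes Q)/W$ and $(E\otimes Q^\pi)/W^\pi$ are rational over $k$.
\end{lem}

\begin{proof}
Let $P$ be one of these varieties. By the theorem of Looijenga and Bernstein--Shvartsman, $P_{\bar k}$ is a weighted projective space. The ample generator of its divisor class group is Galois invariant. The obstruction to representing it by a divisor over $k$ lies in the kernel of $\Br(k)\to\Br(k(P))$. This kernel is trivial, since $k(P)$ is contained in the function field of an abelian variety over $k$. Let $D$ be such a divisor. The graded ring $R=\bigoplus_{m\geq0}H^0(P,\cO(mD))$ becomes a polynomial ring on homogeneous generators over $\bar k$. So homogeneous lifts of a $k$-basis of $R_+/R_+^2$ are algebraically independent generators of $R$. The field $k(P)$ is generated by a basis of the group of Laurent monomials of degree zero in these generators, and hence is purely transcendental.
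\end{proof}

\section{Construction of some representations of the elliptic braid group}

\begin{defn}
A homomorphism $\rho:\Gamma\to G$ is {\it admissible} if all $\rho(T_i)$ are root elements. Two homomorphisms are {\it equivalent} if they differ by an element of $\Aut(G)$.
\end{defn}

If $\rho$ is admissible, then so is $\rho\circ g_*$ for $g\in\SL(\Lambda)$, and $\tr(\rho(X_i))$ is defined by \eqref{eq:Xi}. For a primitive vector $\gamma\in\Lambda$, choose $g\in\SL(\Lambda)$ with $gb=\gamma$ and put
$$Z_\gamma(\rho)=\tr\big(\rho(g_*X_2)\big).$$
The stabilizer of $b$ is generated by $U$. So by Lemma~\ref{lem:SL2} this does not depend on $g$, and
\begin{equation}\label{eq:Zequiv}
Z_{-\gamma}(\rho)=Z_\gamma(\rho),\qquad Z_\gamma(\rho\circ g_*)=Z_{g\gamma}(\rho)\quad\text{for all } g\in\SL(\Lambda).
\end{equation}
Equivalent homomorphisms have the same invariants $Z_\gamma$.

\subsection{The representations.}
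Let $z\in K\setminus\{0,\pm1\}$ and $w\in K^\times$. For $i\in I$ put
$$z_i=\begin{cases}z&(i=2,3,5)\\-z&(i=0,1,4,6)\end{cases},\qquad
\lambda_i=\frac{z_i-1}{z_i+1},\qquad
u_i=\begin{cases}w^{-1}&(i=0)\\1&(i\neq0)\end{cases}.$$
For adjacent $i,j$ we have $z_j=-z_i$, and therefore $\lambda_i\lambda_j=1$. Let
\begin{equation}\label{eq:xi}
x_i=\lambda_i\,(h_i+u_ie_i-u_i^{-1}f_i).
\end{equation}
This is a nonzero nilpotent element of the Lie algebra of $S_i$, so $1+x_i\in S_i$ is a root element.

\begin{prop}\label{prop:model}
There is an admissible homomorphism $\rho_{z,w}:\Gamma\to G$ with
$$\rho_{z,w}(T_i)=1+x_i,\qquad\rho_{z,w}(X_i)=\alpha_i^\vee(z_i)\qquad(i\in I).$$
It satisfies
\begin{equation}\label{eq:symm}
\rho_{z,w}\circ U_*=\rho_{z,zw},\qquad\sigma\circ\rho_{z,w}=\rho_{z^{-1},w^{-1}},\qquad\pi\circ\rho_{z,w}=\rho_{z,w}\circ\pi .
\end{equation}
\end{prop}

\begin{proof}
Define a homomorphism $Q\to\TT$, $\mu\mapsto d_\mu$, by $d_{\alpha_i}=\alpha_i^\vee(z_i)$ for $1\leq i\leq6$. The coefficients of $\alpha_2,\alpha_3,\alpha_5$ in $\theta$ are even, so $d_{\alpha_0}=\alpha_0^\vee(-z)=\alpha_0^\vee(z_0)$. Checking on the basis of $Q$, we find
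$$\Ad(d_\mu)\,e_i=(-z_i)^{(\mu,\alpha_i)}e_i\qquad(\mu\in Q,\ i\in I).$$
So $d_\mu$ centralizes $S_i$ if $(\mu,\alpha_i)=0$. If $(\mu,\alpha_i)=-1$, then in $S_i\simeq\SL_2(K)$ we have
$$d_\mu^{-1}(1+x_i)\,d_\mu=\begin{pmatrix}1+\lambda_i&-z_i\lambda_iu_i\\ z_i^{-1}\lambda_iu_i^{-1}&1-\lambda_i\end{pmatrix}=\diag(z_i,z_i^{-1})\,(1+x_i)^{-1},$$
because $1+\lambda_i=z_i(1-\lambda_i)$. This proves \eqref{eq:bern}. If $i\neq j$ are not adjacent, then $S_i$ and $S_j$ commute. If they are adjacent, then $\langle x_i,x_j\rangle=\lambda_i\lambda_j\langle h_i,h_j\rangle=-1$. So \eqref{eq:braid} follows from Lemma~\ref{lem:pairs}~(iii), and $\rho_{z,w}$ exists by Thm.~\ref{thm:vdL}.

The first formula in \eqref{eq:symm} holds because conjugation by $\alpha_2^\vee(z)$ replaces $u_0$ by $z^{-1}u_0$. The second holds because $\sigma$ replaces $(\lambda_i,u_i)$ by $(-\lambda_i,u_i^{-1})$. The third is clear.
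\end{proof}

\subsection{Rigidity.}
The representations just constructed are characterized by their local monodromy:

\begin{prop}\label{prop:rigid}
An admissible homomorphism $\rho$ with $Z_b(\rho)\neq\pm2$ is equivalent to some $\rho_{z,w}$.
\end{prop}

\begin{proof}
In this proof $T_i$ and $X_i$ denote the images under $\rho$. Call $i\in I$ {\it good} if $\tr(X_i)\neq\pm2$. By assumption, $2$ is good.

Let $i$ be good. By Lemma~\ref{lem:pairs}, the root subgroups through $T_i$ and $T_i'=X_iT_i^{-1}$ generate a conjugate $L_i$ of $S_\theta$. Choose an isomorphism $L_i\simeq\SL_2(K)$ under which
$$X_i=\diag(z_i,z_i^{-1}),\quad z_i^2\neq1,\qquad T_i=\begin{pmatrix}t_{11}&t_{12}\\t_{21}&t_{22}\end{pmatrix}.$$
We have $t_{12}t_{21}\neq0$, since otherwise $T_i$ and $T_i'$ would lie in a common Borel subgroup and $X_i=T_i'T_i$ would be unipotent.

Let $j\neq i$. If $j$ is not adjacent to $i$, then $X_j$ commutes with $T_i$ and $T_i'$, so it centralizes $L_i$. If $j$ is adjacent to $i$, then by \eqref{eq:Xi} the map $g\mapsto X_j^{-1}gX_j$ sends $T_i$ to $T_i'$ and $T_i'$ to $X_iT_iX_i^{-1}$. So it is an automorphism of $L_i$. As it fixes $X_i$, it is conjugation by a diagonal matrix, which multiplies the upper right entry by some $\xi$. Now \eqref{eq:Xi} reads
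$$\begin{pmatrix}t_{11}&\xi t_{12}\\ \xi^{-1}t_{21}&t_{22}\end{pmatrix}=\begin{pmatrix}z_it_{22}&-z_it_{12}\\-z_i^{-1}t_{21}&z_i^{-1}t_{11}\end{pmatrix}.$$
Hence $\xi=-z_i$ and $t_{11}=z_it_{22}$. Since $T_i$ is unipotent, it follows that
\begin{equation}\label{eq:shape}
T_i=1+\frac{z_i-1}{z_i+1}\begin{pmatrix}1&u_i\\-u_i^{-1}&-1\end{pmatrix}\qquad\text{for some }u_i\in K^\times .
\end{equation}
Moreover, $\Ad(X_j)$ has the eigenvalue $-z_i^{-1}\neq\pm1$. So $X_j^2$ is not unipotent and $j$ is good. The diagram is connected, so all $i\in I$ are good.

Let $D_i$ be the diagonal torus of $L_i$. We have seen that every $X_j$ centralizes every $D_i$. The weights of $D_j$ on $\mathfrak g$ lie in $\{0,\pm1,\pm2\}$ and $z_j^2\neq1$, so the connected centralizer of $X_j$ in $G$ is the centralizer of $D_j$. Thus the $D_i$ commute, and after conjugation they lie in $\TT$. The subspaces of $\mathfrak g$ of weight $\pm2$ for $D_i$ are lines, and they are stable under $\TT$. Hence there are roots $\beta_i$ with $L_i=S_{\beta_i}$ and $X_i=\beta_i^\vee(z_i)$. For $i\neq j$, the action of $X_j$ on $L_i$ found above gives
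\begin{equation}\label{eq:zij}
z_j^{(\beta_i,\beta_j)}=\begin{cases}-z_i^{-1}&\text{if $i,j$ are adjacent,}\\1&\text{otherwise.}\end{cases}
\end{equation}
So $(\beta_i,\beta_j)\neq0$ exactly if $i,j$ are adjacent. In that case $\beta_i\neq\pm\beta_j$, because some third vertex is adjacent to only one of $i,j$. Thus $(\beta_i,\beta_j)=\pm1$.

A different choice of the isomorphism $L_i\simeq\SL_2(K)$ replaces $(\beta_i,z_i)$ by $(-\beta_i,z_i^{-1})$. As the diagram is a tree, we can therefore arrange that $(\beta_i,\beta_j)=(\alpha_i,\alpha_j)$ for all $i,j\in I$. Comparing Gram determinants shows that $\beta_1,\dots,\beta_6$ is a basis of $Q$. So there is an automorphism of $\Phi$ with $\beta_i\mapsto\alpha_i$ for all $i\in I$. It is induced by an element of $\Aut(G)$, and we may assume that $\beta_i=\alpha_i$. Then \eqref{eq:zij} says that $z_j=-z_i$ for adjacent $i,j$. Finally, conjugation by an element of $\TT$ makes $u_1=\dots=u_6=1$ in \eqref{eq:shape}.
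\end{proof}

\subsection{The action of the modular group.}
We have $Z_b(\rho_{z,w})=z+z^{-1}$. We next show that $w$ plays the same role for $a$ as $z$ does for $b$.

\begin{lem}\label{lem:Za}
There are a sign $\eta=\pm1$ and a rational function $B$ over $\FF_p$, with no poles outside $\{0,\pm1,\infty\}$, such that for all $K$, $z$, $w$
$$Z_a(\rho_{z,w})=\eta\,(w+w^{-1})+B(z).$$
\end{lem}

\begin{proof}
Put $\rho=\rho_{z,w}$. Lemma~\ref{lem:SL2}~(iii) gives $Z_a(\rho)=2+\langle\Ad(\rho(v))x_0,x_2\rangle$. Only $x_0$ depends on $w$, so
$$Z_a(\rho)=B_-(z)\,w^{-1}+B(z)+B_+(z)\,w,\qquad B_-(z)=\lambda_0\,\langle\Ad(\rho(v))e_0,x_2\rangle .$$
Grade $\mathfrak g$ by the height of roots, and put $y_l=\Ad\big(\rho(T_{i_l}^{\pm1}\cdots T_{i_1}^{\pm1})\big)e_0$, with the signs occurring in $v$. We claim that
$$y_l=\pm\lambda_{i_1}\cdots\lambda_{i_l}\,e_{-\theta_l}+(\text{terms of height}<l-11)\qquad(0\leq l\leq10).$$
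This is clear for $l=0$. If it holds for some $l\leq9$, then all terms of $y_l$ have height at most $-2$, so $\langle x_{i_{l+1}},y_l\rangle=0$. By \eqref{eq:Ad}, $y_{l+1}=y_l\pm[x_{i_{l+1}},y_l]$. The claim follows, since $[e_{i_{l+1}},e_{-\theta_l}]=\pm e_{-\theta_{l+1}}$.

As $\theta_{10}=\alpha_2$, we obtain $B_-(z)=\pm\lambda_0\lambda_{i_1}\cdots\lambda_{i_{10}}\lambda_2$, with a sign independent of $z$. By \eqref{eq:chain}, exactly six of these twelve indices lie in $\{2,3,5\}$. So six factors equal $\lambda_2$ and six equal $\lambda_2^{-1}$, and $B_-$ is a constant $\eta=\pm1$. The second formula in \eqref{eq:symm} shows that $B_+(z)=B_-(z^{-1})=\eta$.
\end{proof}

\begin{prop}\label{prop:Zgamma}
Let $\chi:\Lambda\to K^\times$ be the character with $\chi(a)=\eta w$ and $\chi(b)=z$. Then
$$Z_\gamma(\rho_{z,w})=\chi(\gamma)+\chi(\gamma)^{-1}\qquad\text{for all primitive }\gamma\in\Lambda .$$
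\end{prop}

\begin{proof}
Both sides are given by elements of $\FF_p[z^{\pm1},w^{\pm1},(z^2-1)^{-1}]$. So we may assume that $z,w$ are algebraically independent over $\FF_p$. Put $\rho=\rho_{z,w}$ and $Z_\gamma=Z_\gamma(\rho)$. By \eqref{eq:Zequiv}, \eqref{eq:symm} and Lemma~\ref{lem:Za},
\begin{equation}\label{eq:Zamb}
Z_{a+mb}=\eta\,(z^mw+z^{-m}w^{-1})+B(z)\qquad(m\in\ZZ).
\end{equation}
A direct computation from \eqref{eq:Zamb} gives
\begin{align}
\Delta:=Z_{a+b}+Z_{a-b}-Z_aZ_b&=(2-Z_b)\,B(z),\label{eq:D1}\\
Z_{a+b}Z_{a-b}-Z_a^2-Z_b^2&=-4-\Delta\cdot(Z_a-B(z)).\label{eq:D2}
\end{align}
Replacing $\rho$ by $\rho\circ J_*$ interchanges $Z_a$ with $Z_b$ and $Z_{a+b}$ with $Z_{a-b}$, so it does not change the left hand sides. By Prop.~\ref{prop:rigid}, $\rho\circ J_*$ is equivalent to some $\rho_{z',w'}$, where $z'+z'^{-1}=Z_a$. The elements $z,z'$ are algebraically independent, so $\FF_p(z)\cap\FF_p(z')=\FF_p$. Applying \eqref{eq:D1} to both representations shows that $\Delta\in\FF_p$. Applying \eqref{eq:D2} to both shows that
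$$\Delta\cdot(Z_b+B(z))=\Delta\cdot(Z_a+B(z')),$$
so this element also lies in $\FF_p$. By \eqref{eq:D1} it equals $\Delta Z_b+\Delta^2/(2-Z_b)$. Since $Z_b$ is transcendental, we conclude that $\Delta=0$ and $B=0$.

By \eqref{eq:Zamb}, the assertion now holds for $\gamma=a,b,a+b$. Moreover, by Prop.~\ref{prop:rigid}, the left hand side of \eqref{eq:D1} vanishes for every admissible homomorphism with $Z_b\neq\pm2$. Applied to the $\rho\circ g_*$, this gives
$$Z_{\gamma+\gamma'}+Z_{\gamma-\gamma'}=Z_\gamma Z_{\gamma'}$$
for every basis $\gamma,\gamma'$ of $\Lambda$ with $Z_{\gamma'}\neq\pm2$. The function $\chi+\chi^{-1}$ satisfies the same recursion and does not take the values $\pm2$ on primitive vectors. Hence, if the assertion holds for $\gamma$, $\gamma'$ and one of $\gamma\pm\gamma'$, it holds for the other. By the Euclidean algorithm, every primitive vector is reached in this way up to sign.
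\end{proof}

\begin{thm}\label{thm:classification}
For each character $\chi:\Lambda\to K^\times$ with $\chi^2\neq1$ there is, up to equivalence, exactly one admissible homomorphism $\rho_\chi:\Gamma\to G$ such that
$$Z_\gamma(\rho_\chi)=\chi(\gamma)+\chi(\gamma)^{-1}\qquad\text{for all primitive }\gamma\in\Lambda .$$
For $g\in\SL(\Lambda)$, the homomorphisms $\rho_\chi\circ g_*$ and $\rho_{\chi\circ g}$ are equivalent.
\end{thm}

\begin{proof}
By \eqref{eq:Zequiv} we may replace $\chi$ by some $\chi\circ g$, and so assume that $\chi(b)\neq\pm1$. Then $\rho_{\chi(b),\eta\chi(a)}$ has the required invariants. By Prop.~\ref{prop:rigid}, any other solution is equivalent to some $\rho_{z,w}$. The values of $\chi+\chi^{-1}$ at $a,b,a+b$ determine $\chi$ up to inversion, so Prop.~\ref{prop:Zgamma} gives $(z,w)=(\chi(b),\eta\chi(a))^{\pm1}$. These two possibilities are equivalent by \eqref{eq:symm}. The last claim follows from uniqueness and \eqref{eq:Zequiv}.
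\end{proof}

\section{Galois realizations of groups of type $E_6$ and $F_4$}

From now on $K=\overline{\FF}_p$. Then every homomorphism $\Gamma\to G$ or $\Lambda\to K^\times$ has finite image, and it extends to the profinite completion $\widehat\Gamma$ or $\widehat\Lambda$. We fix an integer $n$ such that
\begin{equation}\label{eq:hyp}
n\geq3,\qquad p\nmid n,\qquad(p,n)\neq(3,5),(3,10).
\end{equation}
Let $\zeta\in K$ be a primitive $n$-th root of unity. Let $q=p^d$, with $d\geq 1$ minimal such that $q\equiv\eps\pmod n$ for a sign $\eps=\pm1$. Thus $\FF_q=\FF_p(\zeta+\zeta^{-1})$. We write $E_6^\eps(q)$ for the simple group $E_6(q)$ if $\eps=1$, and for ${}^2E_6(q)$ if $\eps=-1$.

\subsection{The monodromy groups.}\label{sec:mono}
Let ${\rm Fr}_q$ be the standard Frobenius endomorphism of $G$. Put $F={\rm Fr}_q$ if $\eps=1$ and $F=\sigma\circ{\rm Fr}_q$ if $\eps=-1$. The group $H=G^F$ is quasisimple, its centre has order $\gcd(3,q-\eps)$, and its simple quotient is $E_6^\eps(q)$. Moreover, $F$ commutes with $\pi$, and $H^\pi=(G^\pi)^F=F_4(q)$. Every $S_\alpha$ is $F$-stable, with $S_\alpha^F\simeq\SL_2(q)$.

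Let $M_0\subset G^\pi$ be the subgroup generated by the $S_\alpha$ with $\pi\alpha=\alpha$. It is simply connected of type $D_4$, and $M_0^F\simeq\Spin_8^+(q)$. Generating systems like the one in the next lemma were introduced by Phan \cite{Phan}. We include a proof which covers all odd $q$.

\begin{lem}\label{lem:phan}
Let $\eps=-1$ and let $M=G$ or $M=M_0$. Then $M^F$ is generated by the groups $S_\alpha^F$, where $\alpha$ runs through the roots of $M$.
\end{lem}

\begin{proof}
First let $L\simeq\SL_3(K)$ belong to a subsystem of type $A_2$. Then $L^F=\SU_3(q)$, and its three subgroups $S_\alpha^F\simeq\SU_2(q)$ are the stabilizers of the vectors of an orthonormal basis. Let $(v_1,v_2,v_3)$ be a unit vector. The three numbers $v_i^{q+1}+v_j^{q+1}$ $(i<j)$ have sum $2\neq0$, so one of them is nonzero. The group $\SU_2(q)$ is transitive on the vectors of any given nonzero norm. So we can first make one coordinate zero, then move the vector to a basis vector, and then to $(0,0,1)$. Thus the three subgroups generate a group which is transitive on unit vectors and contains the stabilizer of $(0,0,1)$. Hence they generate $L^F$.

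Now fix a root $\alpha$ of $M$. The roots $\beta$ of $M$ with $(\alpha,\beta)=1$ come in pairs $\{\beta,\alpha-\beta\}$. These pairs span subsystems of type $A_2$, with subgroups $L_1,\dots,L_m\supset S_\alpha$. Choose an $S_\alpha$-conjugate of $\alpha^\vee$ which is defined over $\FF_q$ with respect to $F$. It determines opposite $F$-stable parabolic subgroups $P^\pm$ of $M$, with unipotent radicals $R^\pm$. The group $C=R^+\cap S_\alpha$ is central in $R^+$, and $R^+/C$ is the direct product of the groups $(R^+\cap L_r)/C$. Indeed, this is clear for $\alpha^\vee$ itself, and it is preserved by conjugation with $S_\alpha$. All these groups are connected and $F$-stable, so by Lang's theorem $(R^+)^F$ is generated by the $(R^+\cap L_r)^F$. The same holds for $R^-$.

So the group generated by the $S_\beta^F$ contains $\langle(R^+)^F,(R^-)^F\rangle$. The latter group is normalized by $(P^+)^F$ and $(P^-)^F$, which generate $M^F$. It is not central and $M^F$ is quasisimple, so it equals $M^F$.
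\end{proof}

\begin{prop}\label{prop:image}
Let $\rho=\rho_{\zeta,\eta}$. Then $\rho(\Gamma)=H$. If $\Gamma'\subset\Gamma$ is generated by $T_2$, $T_4$, $T_3T_5$, $T_1T_6$ and the $X^\mu$ with $\mu\in Q^\pi$, then $\rho(\Gamma')=H^\pi$.
\end{prop}

\begin{proof}
We have ${\rm Fr}_q\circ\rho_{\zeta,\eta}=\rho_{\zeta^\eps,\eta}$. So $F\circ\rho=\rho$ by \eqref{eq:symm}. Hence $\rho(\Gamma)\subset H$ and $\rho(\Gamma')\subset H^\pi$.

The pair $\rho(T_i),\rho(X_iT_i^{-1})$ is conjugate in $S_i\simeq\SL_2(K)$ to
$$\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad\begin{pmatrix}1&0\\ \xi&1\end{pmatrix},\qquad\text{where }\xi=\pm(\zeta+\zeta^{-1})-2\neq0\ \text{ and }\ \FF_p(\xi)=\FF_q .$$
By Dickson's theorem (\cite{Gorenstein}, Thm.~2.8.4), these matrices generate $\SL_2(q)$, except that for $q=9$ they may generate a group isomorphic to $\SL_2(5)$. If $q=9$, then \eqref{eq:hyp} forces $n=8$, so $\rho(X_i)$ has order $8$ and the exception does not occur. Therefore
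$$\langle\rho(T_i),\rho(X_i)\rangle=S_i^F\qquad(i\in I).$$
It follows that $\rho(\Gamma')$ contains the groups of $F$-fixed points of $S_2$, $S_4$, $S_3'$ and $S_1'$, where $S_i'=\{g\pi(g)\mid g\in S_i\}$. These four are the subgroups $\SL_2(K)$ of $G^\pi$ attached to its simple roots. For $\eps=1$ both claims follow, since a Chevalley group is generated by the root subgroups of the simple roots and their negatives.

Let $\eps=-1$. Each $S_i^F$ contains an element which normalizes $\TT$ and induces the reflection $\bar s_i$. So $\rho(\Gamma)$ contains all $S_\alpha^F$, and it equals $H$ by Lemma~\ref{lem:phan}. In the same way, $\rho(\Gamma')$ contains representatives of all elements of $W^\pi$, and it contains $M_0^F$. Hence it contains
$$N_{G^\pi}(M_0)^F\simeq\Spin_8^+(q).\Sym_3 .$$
This is a maximal subgroup of $F_4(q)$ by \cite{LSS}, Table~5.1. It remains to see that $\rho(T_3T_5)\in S_3'$ does not normalize $M_0$. The group $S_3'$ is not contained in $M_0=N_{G^\pi}(M_0)^\circ$. So $S_3'\cap N_{G^\pi}(M_0)$ is a proper closed subgroup of $S_3'\simeq\SL_2(K)$. It contains the normalizer of a maximal torus, and hence equals this normalizer. As $p$ is odd, it contains no nontrivial unipotent element.
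\end{proof}

\subsection{The Galois action.}\label{sec:galois}
Let $\cE\to\cM=\Spec\QQ[a_4,a_6,(4a_4^3+27a_6^2)^{-1}]$ be the Weierstrass family $y^2=x^3+a_4x+a_6$. Let $\cY\to\cM$ be the family of the varieties $Y_E$, and put $\cB=[\cY/W]$.

Over $\CC$, the map $\cB\to\cM$ is a locally trivial fibration, and $\pi_1(\cM(\CC))$ acts on $\Gamma$ by outer automorphisms through its surjection onto $\SL(\Lambda)$. The fibration has a continuous section: the invariant differential trivializes the Lie algebra of $\cE$, and one takes $\exp(\nu\otimes c)$, where $\nu$ is a sufficiently short positive multiple of the trivializing vector. So $\pi_1(\cB(\CC))=\Gamma\rtimes\pi_1(\cM(\CC))$. Since $\Gamma$ is finitely generated, this decomposition passes to the profinite completions. We obtain an exact sequence of \'etale fundamental groups over $\QQ$,
$$1\longrightarrow\widehat\Gamma\longrightarrow\pi_1(\cB)\longrightarrow\pi_1(\cM)\longrightarrow1 .$$
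Thus each $\tau\in\pi_1(\cM)$ defines an outer automorphism $\tau_*$ of $\widehat\Gamma$. It also acts on the Tate module $\widehat\Lambda$. For the elliptic curve $E$ given by a point of $\cM(k)$, the actions of $\Gal(\bar k/k)$ on the geometric fundamental groups of $[Y_E/W]$ and of $E$ are obtained from these by composition with $\Gal(\bar k/k)\to\pi_1(\cM)$.

If $\rho$ is admissible, then so is $\rho\circ\tau_*$. Indeed, the discriminant of the generic fibre is geometrically irreducible. So $\tau_*$ permutes its inertia groups, which are the conjugates of $\overline{\langle T_i\rangle}$, and $\tau_*(T_i)$ is conjugate to $T_i^m$ with $m\in\widehat\ZZ^\times$.

\begin{prop}\label{prop:galois}
Let $\chi^2\neq1$. For every $\tau\in\pi_1(\cM)$, the homomorphisms $\rho_\chi\circ\tau_*$ and $\rho_{\chi\circ\tau}$ are equivalent.
\end{prop}

\begin{proof}
Let $\Omega$ be the finite set of characters having the same order as $\chi$. By Thm.~\ref{thm:classification} and continuity, the claim holds for all members of $\Omega$ if $\tau$ lies in the geometric fundamental group of $\cM$. So it suffices to prove it for a set of elements $\tau$ which maps onto $\Gal(\overline\QQ/\QQ)$.

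Let $N$ be a common multiple of the orders of the groups $\rho_{\chi'}(\Gamma)$, $\chi'\in\Omega$. Choose a strictly dominant $\mu\in Q$ with $\mu\equiv\alpha_2\pmod{NQ}$. By Lemma~\ref{lem:tate} of the Appendix, we may assume that, for some $\kappa\in\widehat\ZZ^\times$, we have $\tau b=\kappa b$ and $\tau_*(X^\mu)$ is conjugate to $(X^\mu)^\kappa$.

Let $\chi'\in\Omega$. Each of $\rho_{\chi'}$ and $\rho_{\chi'}\circ\tau_*$ takes the same value at $X^\mu$ as at $X_2$. So $(\rho_{\chi'}\circ\tau_*)(X_2)$ is conjugate to $\rho_{\chi'}(X_2)^\kappa$. Comparing eigenvalues by Lemma~\ref{lem:pairs}~(i), we get
$$Z_b(\rho_{\chi'}\circ\tau_*)=\chi'(b)^\kappa+\chi'(b)^{-\kappa}=\chi'(\tau b)+\chi'(\tau b)^{-1}.$$
Now let $\gamma=gb$ with $g\in\pi_1(\cM(\CC))$. Write $\tau g=g'\tau$, where $g'$ lies in the geometric fundamental group. Taking $\chi'=\chi\circ g'$, we find
$$Z_\gamma(\rho_\chi\circ\tau_*)=Z_b(\rho_\chi\circ g'_*\circ\tau_*)=Z_b(\rho_{\chi'}\circ\tau_*)=\chi(\tau\gamma)+\chi(\tau\gamma)^{-1}.$$
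The claim follows from the uniqueness in Thm.~\ref{thm:classification}.
\end{proof}

\subsection{The realizations.}
We now combine the preceding results.

\begin{thm}\label{thm:main}
Let $k$ be a number field over which some elliptic curve has a rational point of order $n\geq3$. Let $p$ be an odd prime with $p\nmid n$ and $(p,n)\neq(3,5),(3,10)$. Let $q=p^d$, with $d\geq1$ minimal such that $q\equiv\eps\pmod n$ for some $\eps=\pm1$. Then $E_6^\eps(q)$, its simply connected version $H$, and $F_4(q)$ occur regularly over $k(t)$.
\end{thm}

\begin{proof}
Let $P\in E'(k)$ have order $n$, and put $E=E'/\langle P\rangle$. The cover $E'\to E$ is Galois over $k$ with group $\ZZ/n\ZZ$. So it defines a character $\chi:\widehat\Lambda\to K^\times$ of order $n$ which is invariant under $\Gal(\bar k/k)$. Embed $\bar k$ into $\CC$ and choose the basis of $\Lambda$ such that $\chi(a)=1$ and $\chi(b)=\zeta$. Then $\rho_\chi$ is the homomorphism $\rho$ of Prop.~\ref{prop:image}.

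Let $\widetilde W=W\rtimes\langle\pi\rangle=W\times\{\pm1\}$, and let $\Pi$ be the \'etale fundamental group of $[Y_E/\widetilde W]$ over $k$. The element $\pi\in\widetilde W$ fixes the base point, so it defines an involution $\iota\in\Pi$. This involution acts on $\Gamma$ by the automorphism $\pi$ of Lemma~\ref{lem:SL2}~(ii). The geometric part of $\Pi$ is $\widehat\Gamma\langle\iota\rangle$, and
$$\Pi/\widehat\Gamma=\Gal(\bar k/k)\times\langle\iota\rangle .$$

{\it Extension of $\rho$.} By Prop.~\ref{prop:galois} and \eqref{eq:symm}, for each $g\in\Pi$ there is $\psi(g)\in\Aut(G)$ with
$$\rho(gxg^{-1})=\psi(g)(\rho(x))\qquad(x\in\widehat\Gamma).$$
An automorphism of $G$ which fixes $H$ pointwise is trivial: it fixes the root subgroups through $\rho(T_i)$ and $\rho(X_iT_i^{-1})$ pointwise, and these generate $G$. So $\psi(g)$ is unique, and $\psi$ is a continuous homomorphism. It maps $\widehat\Gamma$ onto $\overline H=H/Z(H)$, and $\psi(\iota)=\pi$.

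{\it The image of $\psi$.} Each $\psi(g)$ normalizes $H$, so it agrees with $F\psi(g)F^{-1}\in\Aut(G)$ on $H$, and hence commutes with $F$. Thus $\psi(\Pi)\subset G_{\rm ad}^F\rtimes\langle\pi\rangle$. The group $G_{\rm ad}^F/\overline H$ of diagonal automorphisms has order $1$ or $3$ and is inverted by $\pi$. Therefore $\overline H\langle\pi\rangle$ is its own normalizer in $G_{\rm ad}^F\rtimes\langle\pi\rangle$. But $\overline H\langle\pi\rangle=\psi(\widehat\Gamma\langle\iota\rangle)$ is normal in $\psi(\Pi)$. Hence $\psi(\Pi)=\overline H\langle\pi\rangle$.

{\it Lifting to $H$.} Let $\widetilde\Pi$ be the fibre product of $\Pi$ and $H\rtimes\langle\pi\rangle$ over $\overline H\langle\pi\rangle$. The graph of $\rho$ is a normal subgroup of $\widetilde\Pi$, and the quotient is an extension of $\Gal(\bar k/k)\times\langle\iota\rangle$ by $Z(H)$. In this quotient, $(\iota,\pi)$ is an involution which inverts the group $Z(H)$ of odd order and is central modulo $Z(H)$. By the Frattini argument, its centralizer is a complement to $Z(H)$. The preimage of this complement in $\widetilde\Pi$ is the graph of a continuous homomorphism
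$$\widetilde\psi:\Pi\longrightarrow H\rtimes\langle\pi\rangle\qquad\text{with}\quad\widetilde\psi|_{\widehat\Gamma}=\rho,\quad\widetilde\psi(\iota)=\pi .$$

{\it The groups of type $E_6$.} The subgroup $\Pi_0=\widetilde\psi^{-1}(H)$ has index two and contains $\widehat\Gamma$, but not $\iota$. So $\Pi_0/\widehat\Gamma$ is the graph of a character $\delta:\Gal(\bar k/k)\to\widetilde W/W=\{\pm1\}$. This means that $\Pi_0$ is the fundamental group of $[Y_{E^\delta}/W]$ over $k$, where $E^\delta$ is the quadratic twist of $E$ by $\delta$. Both $\Pi_0$ and its geometric part $\widehat\Gamma$ are mapped onto $H$. As $W$ acts generically freely, we obtain a Galois extension of the function field of $(E^\delta\otimes Q)/W$, with group $H$, in which $k$ is algebraically closed. By Lemma~\ref{lem:rational}, this function field is purely transcendental over $k$. A regular realization in several variables specializes to one over $k(t)$ (\cite{FJ}, Section~16.2). So $H$ and its quotient $E_6^\eps(q)$ occur regularly over $k(t)$.

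{\it The group $F_4(q)$.} Put $Y'=Y_E\cap(E\otimes Q^\pi)$, and let $\Pi'$ be the fundamental group of $[Y'/W^\pi]$ over $k$, based at $o$. The element $\pi$ acts trivially on $Y'$ and commutes with $W^\pi$. So the image of $\Pi'\to\Pi$ centralizes $\iota$, and $\widetilde\psi$ maps it into $H^\pi\times\langle\pi\rangle$. Projecting to the first factor gives a homomorphism $\Pi'\to H^\pi=F_4(q)$. The generators of the group $\Gamma'$ in Prop.~\ref{prop:image} are represented by paths in $V^\pi\times V^\pi$. For $T_3T_5$ and $T_1T_6$, one crosses the two orthogonal walls simultaneously. Hence the geometric part of $\Pi'$ is already mapped onto $F_4(q)$. We conclude as before, using the rationality of $(E\otimes Q^\pi)/W^\pi$.
\end{proof}

\begin{cor}\label{cor:main}
Let $p$ be an odd prime. The following groups occur regularly over $\QQ(t)$, and hence as Galois groups over $\QQ$:
\begin{enumerate}
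\item $E_6(p^3)$ if $p\equiv 2,4 \pmod 7$ or $p\equiv 4,7\pmod 9$,
\item ${}^2E_6(p^3)$ if $p\equiv 3,5 \pmod 7$ or $p\equiv 2,5\pmod 9$,
\item $F_4(p^3)$ if $p\not\equiv \pm1,\pm 8\pmod{63}$,
\item $E_6(p^2)$ if $p\not\equiv\pm1\pmod{24}$,
\item ${}^2E_6(p^2)$ if $p\equiv\pm2\pmod 5$ and $p\neq 3$.
\end{enumerate}
The same holds for the simply connected versions of these groups.
\end{cor}

\begin{proof}
For $n=3,\dots,10$ and $n=12$ there are elliptic curves over $\QQ$ with a rational point of order $n$, see \cite{Kubert}. Apply Thm.~\ref{thm:main} with $n=7,9$ for (i)--(iii), with $n=8,12$ for (iv), and with $n=5$ for (v).
\end{proof}

\begin{rem}
In the cases (iv) and (v), Thm.~\ref{thm:main} also yields $F_4(p^2)$. With $n=4$ it yields one of $E_6(p)$, ${}^2E_6(p)$ for every odd prime $p$. By Mazur's theorem \cite{Mazur}, it gives no field of degree $d>3$ when $k=\QQ$. The assumption $p\neq2$ is essential for our construction, since in characteristic two all $\lambda_i$ equal $1$ and the image of $\rho_{z,w}$ normalizes $\TT$.
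\end{rem}

\section{Appendix: The Tate curve}

This section supplies the branch cycle argument used in the proof of Prop.~\ref{prop:galois}. It is an application of Deligne's tangential base points (\cite{Deligne}, \S15) to the Tate curve (\cite{Silverman}, Chap.~V).

\subsection{A tangential base point.}
We keep the notation of Section~\ref{sec:galois} and write $\kappa$ for the cyclotomic character.

\begin{lem}\label{lem:tate}
Let $\mu\in Q$ be strictly dominant. Every element of $\Gal(\overline\QQ/\QQ)$ has a lift $\tau\in\pi_1(\cM)$ such that $\tau b=\kappa(\tau)b$ in $\widehat\Lambda$ and $\tau_*(X^\mu)$ is conjugate to $(X^\mu)^{\kappa(\tau)}$ in $\widehat\Gamma$.
\end{lem}

\begin{proof}
Choose an integer $m>(\theta,\mu)$, and put
$$\cO=\QQ[[t_1,t_2]][(t_1t_2)^{-1}],\qquad\sq=t_1^mt_2 .$$
The Tate curve with parameter $\sq$ defines an $\cO$-point of $\cM$. For $0<j<m$, the Weierstrass coordinates of the point with parameter $t_1^j$ lie in $\QQ[[t_1,t_2]]$. So this point is a section over $\cO$ which is disjoint from the origin. Let $P$ be the section with parameter $t_1$. For each root $\alpha$ we have $0<|(\alpha,\mu)|<m$, so $P\otimes\mu$ is an $\cO$-point of $\cY$. We obtain homomorphisms from $\pi_1(\Spec\cO)$ to $\pi_1(\cE)$ and to $\pi_1(\cB)$, which induce the same homomorphism to $\pi_1(\cM)$.

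By Abhyankar's lemma,
$$\pi_1(\Spec\cO)=\widehat\ZZ(1)^2\rtimes\Gal(\overline\QQ/\QQ),$$
where the second factor acts on the first through $\kappa$. All series involved converge on a small bidisc. So the restrictions of our homomorphisms to $\widehat\ZZ(1)^2$ are the completions of the maps on topological fundamental groups induced by the corresponding holomorphic maps on the part $t_1t_2\neq0$ of this bidisc.

Take a base point with $t_1,t_2$ real and positive. The fibre of $\cE$ there is $\CC^\times/\sq^\ZZ$. Let $b$ be the class of the unit circle and $a$ the class of the segment from $1$ to $\sq$. Since $\pi_1(\cM(\CC))$ maps onto $\SL(\Lambda)$, we can join this point to the given base point of $\cM$ by a path under which the two bases $a,b$ correspond.

Consider the loop $\ell:\varphi\mapsto(e^{i\varphi}t_1,e^{-im\varphi}t_2)$, $0\leq\varphi\leq2\pi$. The parameter $\sq$ is constant along $\ell$, and $P$ runs through the class $b$. In the coordinates of Section~\ref{sec:braid}, the point $P\otimes\mu$ runs through the segment from $(c',0)$ to $(c',\mu)$, where $c'=(\log t_1/\log\sq)\,\mu$. We have $0<\log t_1/\log\sq<1/m$, so $c'\in A$, and this segment represents $X^\mu$.

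An element of $\Gal(\overline\QQ/\QQ)\subset\pi_1(\Spec\cO)$ conjugates $\ell$ to its $\kappa$-th power. So its image $\tau$ in $\pi_1(\cM)$ has both required properties.
\end{proof}

\end{document}
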